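\documentclass[12pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}

\begin{document}

\title{\Large\bfseries Information and coordination:\\[6pt]
Stable violations of Duverger's law and the $M+1$ rule}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Public information about viability is thought to reduce a large election to two serious candidates under plurality rule, three under a runoff, and $M+1$ when $M$ seats are filled by the single non-transferable vote. Pivotal-voter models have equilibria with more candidates, but these are usually set aside as unstable, following Fey's analysis of three-candidate plurality races. We show that this case is the only one in which instability is guaranteed. For every $M$ and every $K\ge M+2$, except $(M,K)=(1,3)$, an open set of electorates has an equilibrium that is asymptotically stable under best-response adjustment and in which all $K$ candidates remain viable as the population grows. The same holds for majority runoff with any $K\ge4$. The results require no private polls and no aggregate uncertainty, and they cover both Poisson and fixed-size electorates. Under plurality rule, the stabilizing force is the desire to block a disliked outsider. In symmetric electorates, sincere voting is stable when $K<2M$ and unstable when $K>2M$.
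\end{abstract}

{\small
\noindent\textbf{JEL Classifications}: C62, C72, D72, D83

\noindent\textbf{Keywords}: strategic voting, polls, Duverger's law, $M+1$ rule, runoff elections, Poisson games.\par}

\section{Introduction}\label{sec:intro}

Polls tell voters which candidates can win, and the voters' reactions determine what the next poll reports. \citet{GVG2026} study one round of this process. In Peru's 2026 runoff-system election, a logistical failure allowed some electors to vote after exit polls had shown several candidates close to second place. The authors estimate that three challengers gained support while the rest of the field, apart from the front-runner, lost it. Their model takes the news as given. It leaves open where the process ends. Once votes and beliefs have adjusted to each other, how many candidates are still in contention?

The standard answer is at most two under plurality rule \citep{Duverger1954}, at most $M+1$ in a district with $M$ seats, and at most three when two candidates advance to a runoff \citep{Cox1997}. Equilibrium alone does not deliver these bounds. Voters abandon a candidate who is clearly behind, but they need not abandon any of several candidates who are tied. The bounds therefore rest on the further claim that such ties are fragile: a candidate who edges ahead attracts more votes, and the tie unravels. \citet{Fey1997} established this for plurality elections with three candidates.

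We show that the claim fails in every other case. Plurality rule admits stable equilibria with $K$ viable candidates for every $K\ge4$. So does majority runoff. With $M\ge2$ seats, the single non-transferable vote admits them for every $K\ge M+2$. In these equilibria all voters are rational and purely instrumental, each candidate obtains about $1/K$ of the vote, and each has a probability of election that stays bounded away from zero as the electorate grows. Small changes in beliefs are corrected, and small changes in the distribution of preferences leave the equilibrium in place.

The mechanism under plurality rule involves a leader, two or more challengers, and an outsider. Some voters like the challengers but strongly dislike the outsider. A shift of votes from the leader to a challenger levels the field and so improves the outsider's chances. These voters can respond by returning to the leader. With three candidates this negative feedback is always weaker than the usual bandwagon effect. With four it can be stronger, and we show how a single source of negative feedback can stabilize an arbitrarily large field.

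The theorem concerns what the theory permits. Stability is local and refers to gradual adjustment, and the electorates in our general construction are special. In districts with three or more seats, however, the $M+1$ bound already fails for every electorate that treats the candidates symmetrically.

Section~\ref{sec:context} reviews the literature. Section~\ref{sec:model} sets out the model and states the theorem. Section~\ref{sec:method} reduces stability to a condition on marginal voters. Section~\ref{sec:results} proves the results, and Section~\ref{sec:conclusion} concludes.

\section{Background and literature}\label{sec:context}

\subsection{Electoral rules and the number of candidates}

\citet{Palfrey1989} derived Duverger's law from pivotal voting in a large electorate, excluding ties between expected vote shares. \citet{MyersonWeber1993} showed that such ties can arise in equilibrium. Building on the Japanese evidence of \citet{Reed1990}, \citet{Cox1994} extended the analysis to $M$ seats. He distinguished Duvergerian equilibria, with $M+1$ vote-getters, from non-Duvergerian equilibria, in which several runners-up are tied. \citet{Cox1997} stated the $M+1$ rule and applied it to runoffs. The existence of tied equilibria is thus known. Our question is whether they can be stable.

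\subsection{Related literature}

Three lines of work bear on that question. The first studies adjustment to polls. The closest paper is \citet{Fey1997}, who shows that a sequence of polls moves voters away from non-Duvergerian equilibria with three candidates. Proposition~\ref{prop:three} is a version of his conclusion for our dynamics. Recently, \citet{Weigel2026} proved rapid convergence to two candidates from well-separated polls in a finite electorate with trembling-hand beliefs, and they found cycles near ties.

The second obtains multicandidate support by changing what voters know. \citet{Myatt2007} finds stable incomplete coordination, driven by a negative feedback, when voters have private signals about the electorate. \citet{BCL2017} obtain three-candidate equilibria from aggregate uncertainty about preferences. We keep the classical assumption that the distribution of preferences is common knowledge.

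The third studies runoffs. \citet{Bouton2013} and \citet{BoutonGratton2015} analyze Poisson games with three candidates, where the upper bound of three cannot be violated. To our knowledge, no earlier work gives stable equilibria with more than $M+1$ viable candidates in the classical large-electorate model, under any of the three rules.

Our main tools are standard. They are the normal approximation to large voting games \citep[see][]{Myerson2000}, Laplace's method, and the theorem of \citet{FisherFuller1958} on stabilizing a matrix by rescaling its rows.

\section{Forecasts, pivotal incentives, and stability}\label{sec:model}

\subsection{Rules and electorates}

There are $K\ge3$ candidates, and each voter casts one vote. Ties are broken uniformly at random. We consider two rules.
\begin{itemize}
\item Under the \emph{single non-transferable vote} (SNTV) with $M<K$ seats, the $M$ candidates with the most votes are elected. Plurality rule is the case $M=1$.
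\item Under \emph{majority runoff}, a candidate with more than half of the votes is elected. Otherwise the top two advance, and $j$ defeats $k$ with probability $r_{jk}=1-r_{kj}\in(0,1)$. These probabilities are arbitrary and fixed, as in the baseline model of \citet{BoutonGratton2015}. For this rule we set $M=2$.
\end{itemize}
Let $\pi_k(Y)$ be the probability that $k$ is elected when the tally is $Y$. A voter of type $u\in\R^K$ has expected utility $u\cdot\pi(Y)$. Positive affine transformations of $u$ do not affect her choice. We therefore identify types with the unit sphere of
\[
V=\Bigl\{u\in\R^K:\sum_k u_k=0\Bigr\},
\]
while using other representatives when convenient. An \emph{electorate} is a continuous, strictly positive probability density $f$ on this sphere. The set of electorates carries the supremum norm.

\subsection{Beliefs and best responses}

A public forecast is a vector $x$ of expected vote shares. Our results hold under each of three models of the tally, with precision indexed by $\sigma\to0$.
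\begin{itemize}
\item \emph{Poisson electorate}: the $Y_k$ are independent Poisson variables with means $nx_k$, and $\sigma=(nK)^{-1/2}$.
\item \emph{Fixed electorate}: $Y$ is multinomial with parameters $n$ and $x$, and $\sigma=(nK)^{-1/2}$.
\item \emph{Forecast error}: $Y=x+\sigma\varepsilon$, where $\varepsilon$ is standard normal on $V$.
\end{itemize}
Write $W^\sigma(x)=\E\,\pi(Y)$ and $d_{ij}=e_i-e_j$, where $e_i$ is the $i$th unit vector. In the first two models,
\[
\partial_{d_{ij}}W^\sigma(x)=n\,\E\bigl[\pi(Y'+e_i)-\pi(Y'+e_j)\bigr],
\]
where $Y'$ is the tally of the other voters. Thus type $u$ prefers a vote for $i$ to a vote for $j$ exactly when $u\cdot\partial_{d_{ij}}W^\sigma(x)>0$. In the third model, this inequality defines the choice of a voter of negligible weight.

Let $R^\sigma(x)$ be the vote shares that result when every voter best responds to $x$. An \emph{equilibrium} satisfies $R^\sigma(x)=x$. Near all the equilibria studied below, almost every type has a unique best response and $R^\sigma$ is continuously differentiable.

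\subsection{Stability and the main result}

Forecasts move toward the voting intentions that they induce:
\begin{equation}\label{eq:dynamics}
\dot x=R^\sigma(x)-x.
\end{equation}
This is the best-response dynamic \citep{GilboaMatsui1991,ElySandholm2005}. It describes voters who revise at random times in the light of current polls. An equilibrium is \emph{stable} if it is an asymptotically stable rest point of \eqref{eq:dynamics}. It is \emph{unstable} if the Jacobian of \eqref{eq:dynamics} has an eigenvalue with positive real part.

A rule \emph{sustains $K$ viable candidates} if there is a nonempty open set of electorates for which, in each of the three models and for all small $\sigma$, there is a stable equilibrium $x^\sigma$ with
\begin{equation}\label{eq:viable}
\liminf_{\sigma\to0}\ \min_{1\le k\le K} W^\sigma_k(x^\sigma)>0.
\end{equation}
The electorate is held fixed as $\sigma\to0$. Let $\bar x=(1/K,\dots,1/K)$.

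\begin{theorem}[The number of viable candidates]\label{thm:main}
Let $K\ge M+2$.
\begin{enumerate}
\item[(i)] SNTV with $M$ seats sustains $K$ viable candidates if and only if $(M,K)\ne(1,3)$. In particular, plurality rule sustains every $K\ge4$.
\item[(ii)] Majority runoff sustains every $K\ge4$, whatever the probabilities $r_{jk}$.
\end{enumerate}
In all the affirmative cases, $x^\sigma=\bar x+O(\sigma)$, and the basin of attraction of $x^\sigma$ contains a ball of radius proportional to $\sigma$.
\end{theorem}

\section{Analytical strategy}\label{sec:method}

We first pass to a Gaussian limit that is common to the three models. We then express the response of vote shares in terms of marginal voters. This yields a finite criterion for stability.

\subsection{Close races}

Write $x=\bar x+\sigma z$ with $z\in V$, and let $X\sim N(z,I_K)$. Let $P_k(z)$ be the probability that $k$ is elected when the $M$ largest coordinates of $X$ take the seats or, under runoff, advance to the second round. Every $P_k(z)$ is positive. Adding a constant to all coordinates of $z$ changes nothing, so we also allow $z\in\R^K$.

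\begin{lemma}[Normal approximation]\label{lem:clt}
In each model, $W^\sigma(\bar x+\sigma z)\to P(z)$ locally uniformly on $V$, together with all derivatives in $z$.
\end{lemma}
\begin{proof}
For each $z$, the normalized differences between vote counts converge in law to the differences between coordinates of $X$. The probabilities of a tie and of a first-round majority tend to zero. This gives pointwise convergence.

Next, $W^\sigma(\bar x+\sigma z)=\E_{\bar x}[\pi(Y)L(z)]$. The likelihood ratio $L(z)$ is $\prod_k(1+K\sigma z_k)^{Y_k}$ in the first two models and $\exp(z\cdot\varepsilon-z\cdot z/2)$ in the third. For complex $z$ with $\sum_k z_k=0$, the second moment $\E_{\bar x}|L(z)|^2$ equals $e^{|z|^2}$, $(1+|z|^2/n)^n$, and $e^{|z|^2}$, respectively. The functions therefore extend to a locally bounded family of entire functions, and Vitali's theorem gives the result.
\end{proof}

Define expected utility, the \emph{gain vector}, and its derivative by
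\[
U_u(z)=u\cdot P(z),\qquad g=G(z)u=\nabla U_u(z),\qquad H_u(z)=\nabla^2U_u(z).
\]
Here $G(z)$ is a linear map from $V$ to $V$. In the limit, type $u$ votes for the candidate with the largest gain. Let $F(z)$ be the resulting vote shares, and let $F^\sigma(z)=R^\sigma(\bar x+\sigma z)$. Under SNTV,
\begin{equation}\label{eq:gain}
g_i=\sum_{k\ne i}p_{ik}(z)\,(u_i-u_k),
\end{equation}
where $p_{ik}=p_{ki}>0$ is the density of a tie between $i$ and $k$ for the last seat. In that case $G(z)$ is positive definite on $V$.

\subsection{From marginal voters to vote shares}

A type is \emph{marginal in direction $d_{ij}$} if $g_i=g_j>g_k$ for all $k\notin\{i,j\}$. Since gains sum to zero, such a type has $g_i=g_j>0$.

\begin{lemma}[The response of vote shares]\label{lem:flux}
Suppose that $G(z^*)$ is invertible. Near $z^*$, the maps $F$ and $F^\sigma$ are $C^1$ for small $\sigma$, $F^\sigma\to F$ in $C^1$, and $F$ and $DF$ are jointly continuous in $(z,f)$. Moreover,
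\begin{equation}\label{eq:jacobian}
DF(z^*)=\sum_{i<j}\int d_{ij}\,\bigl(H_u(z^*)\,d_{ij}\bigr)^{\!\top}f(u)\,dm_{ij}(u).
\end{equation}
The finite measure $m_{ij}$ does not depend on $f$. It is carried by the types that are marginal in direction $d_{ij}$, and it gives positive mass to every neighborhood of such a type.
\end{lemma}
\begin{proof}
Extend $f$ to the probability density $\hat f(u)=\chi(|u|)f(u/|u|)$ on $V$, where $\chi$ is smooth with compact support in $(0,\infty)$. For an invertible map $G$, gains have density $\psi(g)=\hat f(G^{-1}g)/|\det G|$. The share of candidate $i$ is the integral of $\psi$ over the fixed cone $C_i=\{g\in V:g_i=\max_kg_k\}$.

Suppose first that $f$ is $C^1$. If $G$ changes at rate $\dot G$, gains move with velocity $\dot GG^{-1}g$. The inward unit normal of $C_i$ on the face $C_i\cap C_j$ is $d_{ij}/\sqrt2$. By the divergence theorem, the vector of shares changes at rate
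\[
\sum_{i<j}\frac{d_{ij}}{\sqrt2}\int_{C_i\cap C_j}\bigl(d_{ij}\cdot\dot GG^{-1}g\bigr)\,\psi(g)\,dg .
\]
Both the shares and this expression are jointly continuous in $(G,f)$. Uniform approximation therefore extends the formula to continuous $f$. The regularity and convergence claims follow from Lemma~\ref{lem:clt}. When $z$ moves in direction $h$, we have $\dot Gu=H_uh$. Integrating out $|u|$ gives \eqref{eq:jacobian}.
\end{proof}

In the coordinates $z$, equation \eqref{eq:dynamics} reads
\begin{equation}\label{eq:zdynamics}
\sigma\dot z=F^\sigma(z)-\bar x-\sigma z.
\end{equation}
For small $\sigma$, stability is thus governed by $DF$. A marginal voter with direction $d$ contributes $d\cdot H_ud$ to the trace of $DF$. If this number is positive, she follows the bandwagon: a shift of votes between her two options pulls her toward the one that gains.

\subsection{A criterion for stability}

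A \emph{stabilizing configuration} consists of a point $z^*$ at which $G(z^*)$ is invertible and $K-1$ marginal types $u_1,\dots,u_{K-1}$, with directions $d_1,\dots,d_{K-1}$, such that the matrix
\[
B_{ab}=d_a\cdot H_{u_a}(z^*)\,d_b
\]
has leading principal minors of signs $-,+,-,\dots$. Multiplying a row by a positive number preserves this property. So does a small change in $z^*$, if we hold the gain vectors $G(z^*)u_a$ fixed.

\begin{proposition}[From marginal voters to stable electorates]\label{prop:criterion}
If a rule has a stabilizing configuration with $K$ candidates, it sustains $K$ viable candidates. The equilibria have the additional properties stated in Theorem~\ref{thm:main}.
\end{proposition}
\begin{proof}
Call a matrix \emph{Hurwitz} if all its eigenvalues have negative real part. There are weights $\omega_a>0$ for which $\operatorname{diag}(\omega)B$ is Hurwitz \citep{FisherFuller1958}. We recall the argument. Suppose that the weighted leading block of order $h-1$ is Hurwitz. When $\omega_h=0$, the block of order $h$ has the same eigenvalues and a simple zero. When $\omega_h>0$ is small, that zero becomes a real eigenvalue. It is negative because the determinant has sign $(-1)^h$.

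Since $\det B\ne0$, the $d_a$ form a basis of $V$. In this basis, $\operatorname{diag}(\omega)B$ is the matrix of
\[
J=\sum_a\omega_a\,d_a\,(H_{u_a}d_a)^\top .
\]
Take $f_0$ to be a small positive constant plus narrow continuous bumps around the normalized types $u_a$. With suitable bump masses, the right side of \eqref{eq:jacobian}, evaluated at $f_0$, is arbitrarily close to $J$, and hence Hurwitz. Multiply $f_0$ by a small positive number, so that each candidate's voters have mass below $1/K$. Then add continuous bumps among voters with strict best responses until each candidate's voters have mass exactly $1/K$. These additions do not affect \eqref{eq:jacobian}. The result is an electorate for which $F(z^*)=\bar x$ and $DF(z^*)$ is Hurwitz.

By Lemma~\ref{lem:flux} and the implicit function theorem, every nearby electorate has a point $z_f$ near $z^*$ with the same two properties. Fix such an electorate. The right side of \eqref{eq:zdynamics} converges to $F-\bar x$ in $C^1$ near $z_f$. For small $\sigma$ it therefore has a zero $z^\sigma\to z_f$. A quadratic Lyapunov function for $DF(z_f)$, centered at $z^\sigma$, decreases strictly along \eqref{eq:zdynamics} on a neighborhood whose size does not depend on $\sigma$. Finally, $W^\sigma_k(\bar x+\sigma z^\sigma)\to P_k(z_f)>0$.
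\end{proof}

\subsection{Unlikely outcomes}

We construct configurations at points where some outcomes are unlikely. The following form of Laplace's method gives the required derivatives.

\begin{lemma}[Distant events]\label{lem:laplace}
Let $C=\{y\in\R^K:\nu\cdot y\ge0\text{ for all }\nu\in\mathcal N\}$ with $\mathcal N$ finite, and let $P_C(z)=\Pr(X\in C)$. Let $\mathcal N_0\subseteq\mathcal N$ be linearly independent, and let $\Pi$ be the orthogonal projection onto its span. Suppose that, along a sequence of points $z$, there are vectors $\lambda=\sum_{\nu\in\mathcal N_0}\eta_\nu\nu$ with every $\eta_\nu\to\infty$, such that
\[
\nu\cdot(z+\lambda)=0\quad(\nu\in\mathcal N_0),\qquad
\nu\cdot(z+\lambda)\to\infty\quad(\nu\notin\mathcal N_0).
\]
Then, for a constant $c_0>0$,
\[
P_C\sim\frac{c_0\,e^{-|\lambda|^2/2}}{\prod_\nu\eta_\nu},\qquad
\nabla\log P_C=\lambda+o(1),\qquad \nabla^2\log P_C\to-\Pi .
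\]
\end{lemma}
\begin{proof}
The density of $X$ at $z+\lambda+y$ is a constant times
\[
e^{-|\lambda|^2/2}\exp\Bigl(-\sum_{\nu\in\mathcal N_0}\eta_\nu\,\nu\cdot y-|y|^2/2\Bigr).
\]
Use the coordinates $s_\nu=\eta_\nu\,\nu\cdot y\ge0$ and $y'=(I-\Pi)y$. The second factor, multiplied by the indicator of the remaining constraints, is bounded by $\exp(-\sum_\nu s_\nu-|y'|^2/2)$ and converges pointwise to it. Dominated convergence gives the first claim. It also shows that, conditional on $X\in C$, the mean of $X-z-\lambda$ tends to zero and its covariance tends to $I-\Pi$. The other claims follow from
\[
\nabla\log P_C=\E[X-z\mid X\in C],\qquad
\nabla^2\log P_C=\operatorname{Cov}(X\mid X\in C)-I.\qedhere
\]
\end{proof}

\section{Results}\label{sec:results}

\subsection{Plurality rule with three candidates}

\begin{proposition}[Three candidates]\label{prop:three}
Let $(M,K)=(1,3)$. At every $z$, every marginal type satisfies $d\cdot H_ud>0$. Consequently, for every electorate, equilibria satisfying \eqref{eq:viable} are unstable for all small $\sigma$.
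\end{proposition}
\begin{proof}
Let $d=e_1-e_2$ and normalize $u_3=0$. By \eqref{eq:gain}, a least-preferred candidate has a nonpositive gain. Hence $u_1,u_2>0$. Indifference means that
\begin{equation}\label{eq:indifference}
\partial_dU_u=2p_{12}(u_1-u_2)+p_{13}u_1-p_{23}u_2=0.
\end{equation}
Let $\phi$ and $\Phi$ be the standard normal density and distribution function. For distinct $i,j,k$,
\[
p_{ij}=\frac1{\sqrt2}\,\phi\Bigl(\frac{z_i-z_j}{\sqrt2}\Bigr)\,
\Phi\Bigl(\frac{z_i+z_j-2z_k}{\sqrt6}\Bigr).
\]
Thus $\partial_d\log p_{12}=z_2-z_1$. The inequality $\phi(t)/\Phi(t)>-t$ gives
\[
\partial_d\log p_{13}>-\frac{z_1-z_3}2-\frac{z_1+z_3-2z_2}2=z_2-z_1 .
\]
Exchanging candidates 1 and 2 gives $\partial_d\log p_{23}<z_2-z_1$. Differentiating the expression in \eqref{eq:indifference} therefore yields $\partial_d^2U_u>(z_2-z_1)\,\partial_dU_u=0$.

By \eqref{eq:jacobian}, $DF(z)$ has positive trace at every $z$. If $x_i-x_j=t\sigma>0$, Chebyshev's inequality gives $W^\sigma_j(x)\le K/t^2$ in each model. Hence \eqref{eq:viable} keeps $z^\sigma=(x^\sigma-\bar x)/\sigma$ bounded. By Lemma~\ref{lem:flux} and compactness, the Jacobian $\sigma^{-1}DF^\sigma(z^\sigma)-I$ has positive trace for small $\sigma$.
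\end{proof}

\subsection{Plurality rule with four or more candidates}

\begin{proposition}[A leader, challengers, and an outsider]\label{prop:plurality}
Plurality rule has a stabilizing configuration for every $K\ge4$.
\end{proposition}
\begin{proof}
Label the candidates as a leader $0$, challengers $1,\dots,N$, and an outsider $*$, where $N=K-2\ge2$. Coordinates are listed in this order. The index $k$ ranges over challengers, and $c$ over challengers and the outsider. Set
\[
z=\theta\,(0,-2,\dots,-2,-N-6),
\]
with $\theta$ large, and define a basis of $V$ by
\[
\ell_k=e_k-e_0,\qquad \ell_*=(-3,-1,\dots,-1,N+3).
\]

\smallskip\noindent\emph{Step 1: winning probabilities.}
Apply Lemma~\ref{lem:laplace} to the event that $c$ wins, with $\lambda=\theta\ell_c$. For challenger $k$, the point $z+\lambda$ has $k$ tied with the leader at $-\theta$ and everyone else at or below $-2\theta$. Thus $\mathcal N_0=\{e_k-e_0\}$. For the outsider, all coordinates of $z+\lambda$ equal $-3\theta$, and $\ell_*=3(e_*-e_0)+\sum_k(e_*-e_k)$. Thus all constraints belong to $\mathcal N_0$. We obtain
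\[
\ell_c^\theta:=\theta^{-1}\nabla\log P_c\to\ell_c,\qquad
\nabla^2\log P_c\to-\Pi_c,
\]
where $\Pi_k=\ell_k\ell_k^\top/2$ and $\Pi_*$ is the projection onto $V$.

\smallskip\noindent\emph{Step 2: marginal types.}
For coefficients $A=(A_1,\dots,A_N,A_*)$, put $\gamma=\sum_cA_c\ell_c$. Explicitly,
\begin{equation}\label{eq:limitgain}
\gamma_0=-\sum_kA_k-3A_*,\qquad \gamma_k=A_k-A_*,\qquad \gamma_*=(N+3)A_* .
\end{equation}
Let $A^\theta\to A$ solve $\sum_cA^\theta_c\ell^\theta_c=\gamma$. The type with $u_0=0$ and $u_c=A_c^\theta/P_c(z)$ has gain vector exactly $\theta\gamma$, and
\begin{equation}\label{eq:hessian}
H_u=\sum_cA_c^\theta\bigl(\theta^2\,\ell_c^\theta(\ell_c^\theta)^\top+\nabla^2\log P_c\bigr).
\end{equation}
If $\gamma$ has exactly two largest coordinates, this type is marginal for all large $\theta$. Let $d$ be its direction, so that $\gamma\cdot d=0$. For every $d'$,
\begin{equation}\label{eq:first}
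\theta^{-2}\,d\cdot H_ud'\to\sum_cA_c\,(\ell_c\cdot d)(\ell_c\cdot d').
\end{equation}

\smallskip\noindent\emph{Step 3: the last column.}
The limit in \eqref{eq:first} vanishes at $d'=v$, where $v\in V$ solves $\ell_c\cdot v=1$ for all $c$. In this direction we need the second term of \eqref{eq:hessian}. Up to a constant vector, $v$ equals $(0,1,\dots,1,\frac{N+1}{N+3})$. Subtracting the mean gives
\[
v_*=\frac{1-N}{(N+2)(N+3)}<0 .
\]
Also, up to a constant vector,
\[
\tfrac12\ell_*-v=\mu e_*,\qquad \mu=\frac{N+6}2-\frac{N+1}{N+3}>0 .
\]
Let $v^\theta\to v$ solve $\ell^\theta_c\cdot v^\theta=1$ for all $c$. The first term of \eqref{eq:hessian} contributes exactly $\theta^2\gamma\cdot d=0$ to $d\cdot H_uv^\theta$. Using $\gamma\cdot d=0$ once more,
\begin{equation}\label{eq:second}
d\cdot H_uv^\theta\to-\frac12\sum_kA_k\,\ell_k\cdot d-A_*\,v\cdot d
=A_*\bigl(\tfrac12\ell_*-v\bigr)\cdot d=\mu A_*\,(e_*\cdot d).
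\end{equation}

Now take $N+1$ marginal types whose directions $d_a$ form a basis of $V$. Write $v=\sum_a\alpha_ad_a$, and suppose that $\alpha_{N+1}\ne0$. Let $B^\circ$ be the matrix whose row $a$ consists of the limits \eqref{eq:first} for type $a$ at $d'=d_1,\dots,d_N$, followed by the limit \eqref{eq:second}. Replacing $d_{N+1}$ by $v^\theta$ in the last column of $B$ multiplies $\det B$ by a number tending to $\alpha_{N+1}$. We therefore have a stabilizing configuration for large $\theta$ if
\begin{equation}\label{eq:goal}
\begin{gathered}
\text{the leading minor of $B^\circ$ of order $h$ has sign $(-1)^h$ for $h\le N$,}\\
\text{and $\alpha_{N+1}\det B^\circ$ has sign $(-1)^{N+1}$.}
\end{gathered}
\end{equation}

\smallskip\noindent\emph{Step 4: four candidates.}
For $N=2$, take the three types in Table~\ref{tab:types}.

\begin{table}[ht]
\centering
\caption{Marginal types for a four-candidate plurality election.}
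\label{tab:types}
\small
\begin{tabular}{ccccc}
\toprule
Type & Direction $d$ & $(A_1,A_2,A_*)$ & $(\gamma_0,\gamma_1,\gamma_2,\gamma_*)$ & $(\ell_1\cdot d,\ \ell_2\cdot d,\ \ell_*\cdot d)$\\
\midrule
1 & $e_1-e_0$ & $(4,2,-5)$ & $(9,9,7,-25)$ & $(2,1,2)$\\
2 & $e_*-e_2$ & $(0,6,1)$ & $(-9,-1,5,5)$ & $(0,-1,6)$\\
3 & $e_*-e_0$ & $(0,-8,1)$ & $(5,-1,-9,5)$ & $(1,1,8)$\\
\bottomrule
\end{tabular}
\end{table}

Equations \eqref{eq:first} and \eqref{eq:second} give
\[
B^\circ=\begin{pmatrix}-2&-62&0\\ 6&42&\mu\\ 8&56&\mu\end{pmatrix},
\]
with leading minors $-2$, $288$, and $-96\mu$. Here $v=(-13,7,7,-1)/20=(7d_1-7d_2+6d_3)/20$, so $\alpha_3>0$. Thus \eqref{eq:goal} holds.

\smallskip\noindent\emph{Step 5: five or more candidates.}
Let $N\ge3$ and $d_k=e_k-e_0$ for $k\le N$. Consider coefficients with
\[
A_k=1,\qquad s=\sum_{j\le N,\ j\ne k}A_j,\qquad A_*=-1-s/2 .
\]
By \eqref{eq:limitgain}, they define a marginal type in direction $d_k$ whenever $A_j<1$ for all challengers $j\ne k$ and $(N+4)A_*<1$. We have $\ell_k\cdot d_k=\ell_*\cdot d_k=2$, and $\ell_j\cdot d_k=1$ for $j\ne k$. The corresponding row of $B^\circ$ is therefore
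\[
B^\circ_{kk}=-s,\qquad B^\circ_{kj}=A_j-2-s\quad(j\le N,\ j\ne k),\qquad B^\circ_{k,N+1}=0 .
\]
Given small numbers $b_1,\dots,b_N$, choose the remaining coefficients as follows.
\begin{itemize}
\item For type $1$, set $A_j=-b_1/(N-1)$ for $2\le j\le N$. Then $s=-b_1$.
\item For type $k\ge2$, set $A_1=0$ and $A_j=-(2+b_k)/(N-2)$ for challengers $j\notin\{1,k\}$. Then $s=-2-b_k$.
\end{itemize}
All these types are marginal, and $B^\circ_{k1}=b_k$ for every $k\le N$. Put $\tau=2/(N-2)$. For $2\le j,k\le N$,
\[
B^\circ_{1j}=-2+O(|b|),\qquad
B^\circ_{kj}=(2+\tau)\mathbf 1\{j=k\}-\tau+O(|b|).
\]
Subtract $\tau/2$ times the first row from each of the rows $2,\dots,N$. The leading minor of order $h\le N$ is then seen to be
\[
(2+\tau)^{h-1}\Bigl[b_1+\frac2{2+\tau}\sum_{k=2}^h\Bigl(b_k-\frac\tau2b_1\Bigr)\Bigr]+O(|b|^2).
\]
Set $b_1=-\delta$ and $b_k=\delta\bigl[(-1)^k(2+\tau)-\tau/2\bigr]$ for $k\ge2$. The bracket equals $(-1)^h\delta$, so these minors alternate when $\delta>0$ is small. Fix such a $\delta$.

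For the last type, take $d_{N+1}=e_*-e_1$, $A_1=N+4$, $A_*=1$, and all other coefficients zero. It is marginal by \eqref{eq:limitgain}. The last column of $B^\circ$ is $(0,\dots,0,\mu)^\top$, and $\alpha_{N+1}=v_*<0$. This proves \eqref{eq:goal}.
\end{proof}

\paragraph{An illustrative blocking vote.}
Type 1 in Table~\ref{tab:types} prefers both challengers to the leader and ranks the outsider last. Her incentive to vote for challenger 1 instead of the leader is proportional to $8+2-10=0$. The three terms are the value of helping challenger 1, the value of helping challenger 2 by weakening the leader, and the cost of helping the outsider. As votes move from the leader to challenger 1, these terms grow at relative rates $2$, $1$, and $2$. The net change is $16+2-20<0$, so she moves back to the leader. The sign is negative only because of the second challenger, which is why the mechanism needs four candidates.

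\subsection{Multimember districts and runoffs}

We extend the construction by adding a candidate who is very likely to win a seat or to reach the second round.

\begin{proposition}[Adding a front-runner]\label{prop:front}
Let $2\le M\le K-2$. Consider SNTV with $M$ seats or, if $M=2$, majority runoff. The rule has a stabilizing configuration with $K$ candidates in each of the following cases:
\begin{enumerate}
\item[(a)] SNTV with $M-1$ seats has one with $K-1$ candidates;
\item[(b)] $(M,K)=(2,4)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Tildes refer to the smaller contest, in which candidates $1,\dots,K-1$ compete for $M-1$ seats. Its vectors are embedded in $\R^K$ by appending a zero. Fix a point $\tilde z$ whose $M$ largest coordinates, indexed by $S^*$, strictly exceed the others. Put $z=(\tilde z,Z)$ and let $Z\to\infty$.

\smallskip\noindent\emph{Step 1: types.}
For $\tilde u\in\tilde V$ and $T\in\R$, define $u=(\tilde u,T)$ under SNTV. Under runoff, define $u_K=0$ and $u_j=(\tilde u_j-T)/r_{jK}$ for $j<K$. Let $P_S$ be the probability that $S$ is the set of the top $M$ candidates. In both cases,
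\begin{equation}\label{eq:decomposition}
U_u=\text{constant}+\tilde U_{\tilde u}-TQ+\mathcal E_{\tilde u},\qquad
Q=\sum_{|S|=M,\ K\notin S}\kappa_SP_S,
\end{equation}
with constants $\kappa_S>0$. Under SNTV, $\kappa_S=1$. Under runoff, the pair $\{j,K\}$ is worth $\tilde u_j-T$, and
\[
\kappa_{\{j,k\}}=\frac{r_{jk}}{r_{jK}}+\frac{r_{kj}}{r_{kK}}-1>0 .
\]
The remainder $\mathcal E_{\tilde u}$ is the expectation of a fixed bounded function of $X$. That function is linear in $\tilde u$ and vanishes when candidate $K$ is among the top $M$. Derivatives in $z$ insert polynomials in $X-z$ into the expectation. By the Cauchy--Schwarz inequality, the first two derivatives of $\mathcal E_{\tilde u}$ are $o(|\tilde u|)$.

\smallskip\noindent\emph{Step 2: the front-runner's risk.}
For $S\not\ni K$, apply Lemma~\ref{lem:laplace} to $P_S$ with $\mathcal N_0=\{e_j-e_K:j\in S\}$. The vector $\lambda=\lambda_S$ moves the coordinates in $S\cup\{K\}$ to their mean. Hence
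\[
|\lambda_S|^2=\frac{M}{M+1}Z^2-\frac{2Z}{M+1}\sum_{j\in S}\tilde z_j+O(1).
\]
For $S\ne S^*$, it follows that $P_S$ and its first two derivatives are exponentially small relative to $P_{S^*}$. Define
\[
\Lambda=\frac{MZ}{M+1},\qquad q=e_K-\frac1M\sum_{j\in S^*}e_j .
\]
Since $\lambda_{S^*}=-\Lambda q+O(1)$, we get $\nabla Q/Q=-\Lambda(q+o(1))$ and $\nabla^2Q/Q=\Lambda^2(qq^\top+o(1))$. Write $T=\beta/(\Lambda Q(z))$. Then \eqref{eq:decomposition} gives
\begin{equation}\label{eq:extended}
\begin{aligned}
g&=\tilde G\tilde u+\beta q+o(|\tilde u|+|\beta|),\\
H_u&=\tilde H_{\tilde u}-\beta\Lambda\,qq^\top+o(|\tilde u|+\Lambda|\beta|).
\end{aligned}
\end{equation}
The map $(\tilde u,\beta)\mapsto\tilde G\tilde u+\beta q$ is an isomorphism onto $V$. Thus $G(z)$ is invertible for large $Z$.

\smallskip\noindent\emph{Step 3: marginal types.}
Take marginal types $\tilde u_1,\dots,\tilde u_{K-2}$ of the smaller contest, with directions $d_a$ and an invertible matrix $\tilde B$. Choose any real numbers $t_a$, and extend type $a$ by setting $\beta=t_a/\Lambda$. Its gain vector tends to $\tilde G\tilde u_a$, whose two largest coordinates are positive. An $o(1)$ change in $\tilde u_a$ restores exact indifference, so the extended type is marginal. By \eqref{eq:extended},
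\[
H_{u_a}d_a\to\tilde H_{\tilde u_a}d_a-t_a(q\cdot d_a)\,q .
\]
For the last type, take $d_{K-1}=e_K-e_1$ and $\beta=1$. Choose $\tilde u$ so that $\tilde G\tilde u+q$ equals $1$ at candidates $1$ and $K$, and $-2/(K-2)$ elsewhere. Again, an $o(1)$ change makes the type exactly marginal. Its vector $H_ud_{K-1}$, divided by the positive number $\Lambda\,q\cdot d_{K-1}$, tends to $-q$.

After this rescaling of the last row, $B$ converges. The leading block of order $K-2$ of its limit is
\begin{equation}\label{eq:block}
\tilde B_{ab}-t_a\,(q\cdot d_a)(q\cdot d_b).
\end{equation}
To compute the full determinant, first remove the terms in $t_a$ by adding multiples of the last row. Then replace $d_{K-1}$ in the last column by $w=e_K-\frac1{K-1}\sum_{j<K}e_j$. This is a column operation, because $w-d_{K-1}\in\tilde V$. The vector $w$ is orthogonal to $\tilde V$, so the first $K-2$ entries of the new column vanish. The determinant is therefore
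\begin{equation}\label{eq:fulldet}
-(q\cdot w)\det\tilde B=-\frac K{K-1}\det\tilde B .
\end{equation}

\smallskip\noindent\emph{Step 4: the two cases.}
In case (a), start from a stabilizing configuration of the smaller contest, perturbed so that $\tilde z$ has distinct coordinates. Take all $t_a=0$. By \eqref{eq:block} and \eqref{eq:fulldet}, the minors alternate for large $Z$.

In case (b), the smaller contest is a three-candidate plurality race. At $\tilde z=0$, take marginal types in directions $d_1=e_1-e_3$ and $d_2=e_2-e_3$. Each is symmetric in the two candidates between whom it is indifferent, so $\tilde H_{\tilde u_a}d_a$ is a multiple of $d_a$. The multiple is positive by Proposition~\ref{prop:three}, and we scale it to one. Now move to $\tilde z=(\delta,\delta,0)$ with $\delta>0$ small, holding gain vectors fixed. Then $S^*=\{1,2\}$ and $q\cdot d_1=q\cdot d_2=-1/2$. With $(t_1,t_2)=(12,-4)$, the matrix $\tilde B$ and the block \eqref{eq:block} are close to
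\[
\begin{pmatrix}2&1\\1&2\end{pmatrix}\qquad\text{and}\qquad
\begin{pmatrix}-1&-2\\2&3\end{pmatrix},
\]
respectively. The three leading minors of the limit are thus close to $-1$, $1$, and $-4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:three} excludes $(M,K)=(1,3)$. Propositions~\ref{prop:plurality} and~\ref{prop:front}(b) give stabilizing configurations for SNTV at $(1,K)$ with $K\ge4$, and at $(2,4)$. Every other pair with $K\ge M+2$ is reached from one of these by repeatedly adding a seat and a candidate, as in Proposition~\ref{prop:front}(a). For runoff, use part (b) when $K=4$, and part (a) with Proposition~\ref{prop:plurality} when $K\ge5$. Proposition~\ref{prop:criterion} completes the proof.
\end{proof}

\subsection{Symmetric electorates}

In multimember districts, no special choice of preferences is needed. Call an electorate \emph{symmetric} if $f$ is invariant under permutations of the candidates. The uniform distribution is an example.

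\begin{proposition}[The threshold $2M$]\label{prop:symmetric}
Under SNTV with a symmetric electorate and small $\sigma$, sincere voting is an equilibrium with shares $\bar x$. It is stable if $K<2M$ and unstable if $K>2M$.
\end{proposition}
\begin{proof}
A linear map on $V$ that commutes with all permutations is a scalar. This applies to $DF(0)$, to $G(0)$, and to the counterpart of $G(0)$ at each $\sigma$. The last two are positive for small $\sigma$, so voting is sincere at $\bar x$. By Lemma~\ref{lem:flux}, it remains to show that $d\cdot H_u(0)d$ has the sign of $K-2M$ for every marginal type.

Let $d=e_1-e_2$ and $u\in V$, so that $u_1=u_2>0$. All derivatives are taken at zero. By symmetry, and because $\sum_kP_k=M$,
\[
d\cdot H_ud=-Ku_1\,\partial_d^2P_3 .
\]
Put $a=\partial_3^2P_3$. The Hessian of $P_3$ has trace $\E[(|X|^2-K)\mathbf 1\{3\text{ is elected}\}]$. This is zero, because the length of a centered spherical normal vector is independent of its direction. The rows of the Hessian also sum to zero. Symmetry then gives
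\[
\partial_1^2P_3=\partial_1\partial_3P_3=-\frac a{K-1},\qquad
\partial_1\partial_2P_3=\frac{2a}{(K-1)(K-2)},
\]
and hence
\[
d\cdot H_ud=\frac{2K^2u_1}{(K-1)(K-2)}\,a .
\]
Let $\xi$ be the $M$th largest of $K-1$ independent standard normal variables. Since $P_3=\E\,\Phi(z_3-\xi)$ when the other coordinates are zero, $a=\E[\xi\phi(\xi)]$. The ratio of the density of $\xi$ at $t>0$ to its density at $-t$ is $[\Phi(t)/(1-\Phi(t))]^{K-2M}$. Thus $a$ has the sign of $K-2M$.
\end{proof}

A five-seat district therefore has a stable equilibrium with nine equally viable candidates, whereas the $M+1$ rule allows six.

\subsection{Considerations}

Three points qualify the interpretation. First, adjustment must be gradual. The eigenvalues of $DR^\sigma$ at our equilibria are of order $1/\sigma$. The discrete process $x\mapsto x+\eta(R^\sigma(x)-x)$ converges locally when $\eta$ is a small multiple of $\sigma$, but it overshoots when $\eta=1$. Requiring stability at $\eta=1$ would not rescue the $M+1$ rule in general, since it would also reject the equilibria with exactly $M+1$ candidates that Proposition~\ref{prop:symmetric} gives for $M\ge2$.

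Second, stability is local. The guaranteed basin has the scale of the uncertainty in the tally, and we make no claim of uniqueness. The electorates behind Theorem~\ref{thm:main} use intense preferences and very unequal densities of marginal voters. The chances of their trailing candidates do not vanish with $\sigma$, but they may be small. We have not determined how common such electorates are, or whether they exist among single-peaked preferences.

Third, the plurality result depends on the shape of the uncertainty. Suppose instead that $P_k(z)=e^{z_k}/\sum_je^{z_j}$, as with extreme-value forecast errors. Then
\[
(H_u)_{ij}=g_i\mathbf 1\{i=j\}-P_ig_j-P_jg_i ,
\]
so every marginal type has $d_{ij}\cdot H_ud_{ij}=g_i+g_j>0$. The trace of $DF$ is then positive for every $K\ge3$. A logit approximation to winning probabilities would thus suggest a general instability result that is false when the uncertainty comes from counting independent voters.

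\section{Conclusion}\label{sec:conclusion}

This paper asks how many candidates can remain viable when rational voters adjust to public information about a large election. Stability rules out a three-way race under plurality rule. It rules out no other number above $M+1$, under plurality rule, SNTV, or majority runoff. Any derivation of Duverger's law or the $M+1$ rule in this model therefore needs something more, such as a restriction on preferences or a theory of how initial expectations are formed.

The results also bear on evidence from fragmented contests such as Peru's. A cluster of challengers that survives repeated polling need not indicate uninformed or expressive voters. It is compatible with fully strategic behavior, and whether it persists depends on the preferences of the marginal voters, including whom they most want to stop.

\end{document}
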